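\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\title{On Minimal Lelong Numbers of Pseudoeffective Line Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem \ref{thm:dense}}
\newtheorem*{thmB}{Theorem \ref{thm:realization}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lnnf}{L_{\mathrm{nnf}}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\mult}{mult}
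\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}

\newcommand{\FirstStatement}{%
There exist a projective manifold $X$ of dimension $6$ and a pseudoeffective line bundle $L$ on $X$ whose non-nef locus is Zariski dense in $X$ and not Zariski closed. This locus is the union of two smooth divisors and countably many subvarieties of codimension at least $2$.}

\newcommand{\SecondStatement}{%
Let $Y$ be a projective manifold, and let $D$ be a pseudoeffective class on $Y$ which is a linear combination of divisor classes with real algebraic coefficients. Then there exist a projective manifold $X$, a surjective holomorphic submersion $\pi\colon X\to Y$, a line bundle $L$ on $X$, an integer $N>0$ and a closed positive $(1,1)$-current $R$ on $X$ with the following properties. The current $R$ is the sum of a smooth form and a real divisor with simple normal crossings, $c_1(L)=N\pi^*D+\{R\}$, and
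\begin{enumerate}
\item[(i)] $\nu(L,x)=N\nu(D,\pi(x))+\nu(R,x)$ for all $x\in X$;
\item[(ii)] $T\mapsto N\pi^*T+R$ is a bijection from the closed positive currents in $D$ onto the closed positive currents in $c_1(L)$.
\end{enumerate}}

\begin{document}

\begin{abstract}
The non-nef locus of a pseudoeffective line bundle is a countable union of analytic sets. Whether this union is always finite has been an open question; Lesieutre's counterexample is a real class with irrational coefficients. We construct a line bundle on a projective sixfold whose non-nef locus is Zariski dense. It is not weakly positive on any Zariski open set, and it has no weak Zariski decomposition. More generally, we show that the positive currents and the minimal Lelong numbers of every pseudoeffective class with algebraic coefficients are realized by a line bundle, up to a fixed current. We also obtain a smooth family of line bundles in which the big members form a countably infinite set.
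\end{abstract}

\maketitle

\section{Introduction}
\noindent
For a pseudoeffective $(1,1)$-class $\alpha$ on a complex projective manifold $X$ with Kähler form $\omega$, the \emph{minimal Lelong number} at $x\in X$ is
\[
\nu(\alpha,x):=\sup_{\eps>0}\ \inf\{\nu(T,x): T\in\alpha\text{ a closed current with }T\geq-\eps\omega\}.
\]
These numbers measure the singularities which the class forces on its currents, see \cite{Bou04,Nak04}. They all vanish if and only if $\alpha$ is nef. The set
\[
\Lnnf(\alpha):=\{x\in X:\nu(\alpha,x)>0\}
\]
is called the \emph{non-nef locus}. In algebraic geometry it is known as the restricted or diminished base locus $\mathbf B_-(\alpha)$. For a vector bundle $E$, one takes the image in $X$ of the non-nef locus of $\cO_{\PP(E)}(1)$.

The non-nef locus is a countable union of proper subvarieties, and it is natural to ask whether finitely many suffice. The question goes back to \cite{ELMNP06}, and it matters for the theory of Monge-Ampère products. The Segre currents of \cite{LRRS18} are defined for metrics whose unbounded locus lies over an analytic set of large codimension. Sera estimates their Lelong numbers and deduces a nefness criterion for such metrics \cite[Cor.~1.6]{Ser22}. Generalizing a theorem of Wu \cite{Wu22}, he obtains a second criterion by approximation, in which the non-nef locus only has to lie in a \emph{countable union} of analytic sets of large codimension \cite[Thm~1.7]{Ser22}. The same distinction separates strong pseudoeffectivity in the sense of \cite{BDPP13} from Viehweg's weak positivity on a Zariski open set, see \cite{BKK15}.

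For real classes, Lesieutre \cite{Les14} answered the question in the negative. He found a pseudoeffective class on a blow-up of $\PP^3$ which has negative degree on a Zariski dense set of curves. His class is an eigenvector of a Cremona transformation. Its degrees on these curves tend to zero, which cannot happen for an integral class. To our knowledge, the case of line bundles has remained open. Our first main result settles it.

\begin{thm}\label{thm:dense}
\FirstStatement
\end{thm}

\begin{rem}
On curves and surfaces, non-nef loci are closed; for surfaces this follows from the Zariski decomposition. We do not know whether an example as in Theorem~\ref{thm:dense} exists in dimension $3$, $4$ or $5$.
\end{rem}

The manifold $X$ is a projectivized split vector bundle $\PP(L_0\oplus L_1)$, and $L$ is $\cO(1)$. The minimal Lelong numbers of $L$ are computed from those of the pseudoeffective classes on the segment between $L_0$ and $L_1$, see Proposition~\ref{pr:split}. This mechanism is due to Cutkosky \cite{Cut86} and Nakayama \cite{Nak04}, who used it to produce irrational Zariski decompositions and line bundles without any Zariski decomposition. Our observation is that a segment with integral endpoints can meet the pseudoeffective cone in \emph{exactly one, irrational, point}. We arrange this on the product of a threefold $Y$ and an abelian surface. The first factor imposes $t\leq\frac{3+\sqrt5}2$ on the parameter $t$ of the segment, and the second imposes $t\geq\frac{3+\sqrt5}2$. Therefore, the line bundle $L$ inherits all singularities of one irrational class on $Y$, for which we take a variant of Lesieutre's example.

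Every point with algebraic coordinates can be singled out in this way. This gives our second main result, which reduces a large part of the pluripotential theory of real classes to that of line bundles.

\begin{thm}\label{thm:realization}
\SecondStatement
\end{thm}

For instance, Theorem~\ref{thm:realization} applies to the eigenclasses of automorphisms and of Cremona transformations. In particular, it applies to the class of \cite{Les14}, which gives another line bundle with dense non-nef locus, in higher dimension.

\medskip

Theorem~\ref{thm:dense} has the following consequences. Part (i) shows that the hypothesis on the unbounded locus in \cite{LRRS18,Ser22} cannot always be achieved by changing the metric, even for a strongly pseudoeffective bundle of rank one. Part (iii) concerns the weak Zariski decompositions of Birkar \cite{Bir12}; for real classes, its analogue is in \cite{Les14}.

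\begin{cor}\label{cr:consequences}
Let $L$ be the line bundle of Theorem~\ref{thm:dense}.
\begin{enumerate}
\item[(i)] Every semipositive singular metric on $L$ has positive Lelong numbers on a Zariski dense set. In particular, its unbounded locus is contained in no proper analytic subset.
\item[(ii)] $L$ is not weakly positive over any nonempty Zariski open set.
\item[(iii)] There is no birational morphism $f\colon X'\to X$ from a projective manifold such that $f^*L$ is numerically the sum of a nef class and an effective real divisor.
\end{enumerate}
\end{cor}

Natural extra assumptions on the line bundle do not restore closedness.

\begin{cor}\label{cr:variants}
\begin{enumerate}
\item[(i)] There is a big line bundle on a projective manifold of dimension $7$ whose non-nef locus is not Zariski closed.
\item[(ii)] There is a projective manifold of dimension $8$ whose anticanonical bundle is pseudoeffective and has Zariski dense non-nef locus.
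\item[(iii)] For every $s\geq1$, there is a pseudoeffective line bundle whose non-nef locus is a Zariski dense countable union of subvarieties of codimension at least $s$.
\end{enumerate}
\end{cor}

By (iii), the countable unions in \cite[Thm~1.7]{Ser22} really occur, for every bound on the codimension. Finally, the construction shows that bigness of line bundles is not a constructible condition in families. Related examples for real classes are given in \cite{Les14,PS13}.

\begin{thm}\label{thm:family}
There exist a smooth projective morphism $\mathcal X\to U$ of relative dimension $5$ onto a smooth curve and a line bundle $\mathcal L$ on $\mathcal X$ such that the set of $u\in U$ for which $\mathcal L|_{\mathcal X_u}$ is big is countably infinite.
\end{thm}

Our method does not decide whether \emph{nefness} of line bundles is Zariski open in complex families.

\medskip

Section~\ref{sc:prelim} collects known facts on minimal Lelong numbers. In Section~\ref{sc:split}, we compute these numbers on projectivized split bundles, and in Section~\ref{sc:threefold}, we construct the class on the threefold $Y$. The two main theorems are proved in Section~\ref{sc:proofs}, and the remaining statements in Section~\ref{sc:applications}.

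\section{Preliminaries}\label{sc:prelim}
\noindent
All manifolds are connected. We view the real Néron-Severi space $N^1(X)_\RR$ inside $H^{1,1}(X,\RR)$, write line bundles additively, and often identify them with their classes. Lelong numbers are normalized by $\nu([Z],x)=\mult_xZ$ for divisors $Z$.

\subsection{Minimal Lelong numbers}
For a line bundle $L$, let $\mult_x|L|$ be the least vanishing order at $x$ of a nonzero section of $L$, or $\infty$ if there is no such section. We use the following results of \cite[Sec.~3 and 5]{Bou04} and \cite[Sec.~1 and 2]{ELMNP06}.

\begin{thm}\label{thm:facts}
Let $X$ be a projective manifold and $x\in X$.
\begin{enumerate}
\item[(a)] The function $\nu(\cdot,x)$ is homogeneous, subadditive and lower semicontinuous on the pseudoeffective cone. It is continuous on the big cone and vanishes on nef classes. Moreover, $\nu(\alpha,x)\leq\nu(T,x)$ for every closed positive current $T\in\alpha$.
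\item[(b)] If $L$ is a big line bundle, then
\[
\nu(L,x)=\inf_{m\geq1}\tfrac1m\mult_x|mL|=\lim_{m\to\infty}\tfrac1{m!}\mult_x|m!\,L|.
\]
\item[(c)] If $\alpha\in N^1(X)_\RR$ is pseudoeffective, then $\Lnnf(\alpha)$ is a countable union of proper subvarieties. It contains every irreducible curve $C$ with $\alpha\cdot C<0$.
\end{enumerate}
\end{thm}

It follows from (a) that
\begin{equation}\label{eq:limit}
\nu(\alpha,x)=\lim_{\eps\searrow0}\nu(\alpha+\eps G,x)\qquad\text{for every ample class }G.
\end{equation}
By (c), the non-nef locus is never all of $X$. Hence, it is not Zariski closed if it is Zariski dense.

For classes $\alpha$ on $Y$ and $\beta$ on $Z$, we set $\alpha\boxplus\beta:=\pr_Y^*\alpha+\pr_Z^*\beta$.

\begin{lma}\label{lm:product}
Let $\alpha\in N^1(Y)_\RR$ and $\beta\in N^1(Z)_\RR$. Then $\alpha\boxplus\beta$ is pseudoeffective, respectively big, if and only if both $\alpha$ and $\beta$ are. In the pseudoeffective case,
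\[
\nu(\alpha\boxplus\beta,(y,z))=\nu(\alpha,y)+\nu(\beta,z).
\]
\end{lma}
\begin{proof}
A closed positive $(1,1)$-current on $Y\times Z$ can be restricted to almost every slice $Y\times\{z\}$ and $\{y\}\times Z$. This gives the claim on pseudoeffectivity. The claim on bigness follows by subtracting a small ample class. For big rational classes, the formula follows from Theorem~\ref{thm:facts}~(b) and the Künneth formula. It extends to big real classes by continuity, and to pseudoeffective classes by \eqref{eq:limit}.
\end{proof}

\subsection{Powers of an elliptic curve}
Let $\Gamma=\CC/\Lambda$ be an elliptic curve, and choose $c>0$ such that $c\,i\,dz\wedge d\bar z$ has mass one on $\Gamma$. To a real symmetric $k\times k$ matrix $M$, we associate the translation invariant form
\[
\theta_M:=c\sum_{j,l}M_{jl}\,i\,dz_j\wedge d\bar z_l\qquad\text{on }\Gamma^k .
\]
We also write $\theta_M$ for its class.

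\begin{lma}\label{lm:abelian}
If $M$ has integer entries, then $\theta_M$ is the class of a line bundle. The class $\theta_M$ is pseudoeffective if and only if $M$ is positive semidefinite, and then it is nef. It is big if and only if $M$ is positive definite.
\end{lma}
\begin{proof}
For $v\in\ZZ^k\setminus\{0\}$, the class $\theta_{vv^{\mathsf T}}$ is the pullback of a point under the homomorphism $z\mapsto\sum v_jz_j$. The matrices $vv^{\mathsf T}$ generate the group of symmetric integer matrices. The average of a positive current in $\theta_M$ over all translations is the form $\theta_M$, which gives the other claims.
\end{proof}

\section{Projectivizations of split vector bundles}\label{sc:split}
\noindent
Let $B$ be a projective manifold, and let $E=L_1\oplus\dots\oplus L_r$ be a sum of $r\geq2$ line bundles on $B$. Let $p\colon\PP(E)\to B$ be the bundle of hyperplanes, and set $\xi:=\cO_{\PP(E)}(1)$. The inclusion $L_i\subset E$ defines a section $s_i$ of $\xi-p^*L_i$. These sections are homogeneous coordinates on the fibres. Their zero divisors $\Delta_i$ are smooth and have simple normal crossings.

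For $t$ in the simplex $\{t\in\RR_{\geq0}^r:\sum t_i=1\}$, we set $L(t):=\sum t_iL_i$. Then
\begin{equation}\label{eq:decomposition}
\xi=p^*L(t)+\sum_i t_i\Delta_i\qquad\text{in }N^1(\PP(E))_\RR.
\end{equation}
Let $\Sigma$ be the compact set of all $t$ in the simplex for which $L(t)$ is pseudoeffective. The following proposition is a version of the computations in \cite{Cut86} and \cite[Ch.~IV]{Nak04}. We include a proof since we need it for classes which are not big.

\begin{prop}\label{pr:split}
The line bundle $\xi$ is pseudoeffective if and only if $\Sigma\neq\emptyset$. In this case, for every $x\in\PP(E)$,
\begin{equation}\label{eq:split}
\nu(\xi,x)=\min_{t\in\Sigma}\Big(\nu\big(L(t),p(x)\big)+\sum_{i:\,x\in\Delta_i}t_i\Big).
\end{equation}
Moreover, $\xi$ is big if and only if $L(t)$ is big for some $t\in\Sigma$.
\end{prop}
\begin{proof}
Set $b:=p(x)$ and $I:=\{i:x\in\Delta_i\}$. If $t\in\Sigma$, then $\xi$ is pseudoeffective by \eqref{eq:decomposition}. Pullback by a submersion preserves Lelong numbers, so $\nu(p^*L(t),x)\leq\nu(L(t),b)$. Together with subadditivity, this gives ``$\leq$'' in \eqref{eq:split}.

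Conversely, assume that $\xi$ is pseudoeffective. Fix an ample line bundle $G$ on $B$ such that $\xi+p^*G$ is ample. For each $j\geq1$, the line bundle $j\xi+p^*G$ is big, and $\nu(j\xi+p^*G,x)\leq j\nu(\xi,x)$. By Theorem~\ref{thm:facts}~(b), there is an $m\geq1$ such that
\[
\mult_x|m(j\xi+p^*G)|\leq m\big(j\nu(\xi,x)+1\big).
\]
We have
\[
H^0\big(\PP(E),m(j\xi+p^*G)\big)=\bigoplus_{a_1+\dots+a_r=mj}H^0\Big(B,\sum_i a_iL_i+mG\Big)\cdot s_1^{a_1}\cdots s_r^{a_r},
\]
where $a_i\geq0$. The least vanishing order in a vector space of sections is attained on any spanning set. Hence, there are a multi-index $a$ and a nonzero section $\sigma$ of $\sum a_iL_i+mG$ with
\[
\ord_b\sigma+\sum_{i\in I}a_i\leq m\big(j\nu(\xi,x)+1\big).
\]
Set $t^{(j)}:=a/(mj)$. Then $L(t^{(j)})+\frac1jG$ is pseudoeffective, and
\[
\nu\big(L(t^{(j)})+\tfrac1jG,\,b\big)+\sum_{i\in I}t_i^{(j)}\leq\nu(\xi,x)+\tfrac1j .
\]
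A subsequence of $t^{(j)}$ converges to a point $t$. Since the pseudoeffective cone is closed, $t\in\Sigma$. Lower semicontinuity gives $\nu(L(t),b)+\sum_{i\in I}t_i\leq\nu(\xi,x)$, which proves \eqref{eq:split}.

If $L(t)$ is big, then for small $\eps>0$,
\[
\xi=\eps(\xi+p^*G)+p^*\big((1-\eps)L(t)-\eps G\big)+(1-\eps)\sum_i t_i\Delta_i
\]
is the sum of an ample and a pseudoeffective class, so it is big. If $\xi$ is big, then $m\xi-p^*G$ has a nonzero section for some $m$. Decomposing it as above, we find a $t$ such that $L(t)-\frac1mG$ is pseudoeffective. Thus, $L(t)$ is big.
\end{proof}

\section{A real class with infinitely many negative curves}\label{sc:threefold}
\noindent
In this section, we construct a class with dense non-nef locus and coefficients in $\QQ(\sqrt5)$. The idea of taking an eigenvector of the Cremona action on nine points in $\PP^3$ is Lesieutre's \cite{Les14}. We choose a different eigenvector and place the points on an elliptic curve. The negative curves can then be found in a pencil of quadrics; compare \cite{LO16}.

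\subsection{The threefold}
Let $\Gamma\subset\PP^3$ be a smooth quartic curve of genus one, and let $h:=\cO(1)|_\Gamma$. We call points $p_1,\dots,p_9\in\Gamma$ \emph{independent} if $h,p_1,\dots,p_9$ are linearly independent over $\ZZ$ in $\Pic(\Gamma)$. Such points exist because $\Gamma$ is uncountable.

Let $Y$ be the blow-up of $\PP^3$ at nine independent points. Then $\Pic(Y)$ has the basis $H,e_1,\dots,e_9$, given by the hyperplane class and the exceptional divisors. We denote the strict transform of $\Gamma$ by the same letter. Independence means that the restriction $\Pic(Y)\to\Pic(\Gamma)$ is injective.

We equip $N^1(Y)_\RR$ with the bilinear form for which this basis is orthogonal, with $\langle H,H\rangle=2$ and $\langle e_i,e_i\rangle=-1$. A vector $r$ with $\langle r,r\rangle=-2$ defines the reflection $s_r(x):=x+\langle x,r\rangle r$. Set
\[
a:=H-e_1-e_2-e_3-e_4 .
\]
Let $W$ be the group generated by $s_a$ and the permutations of $e_1,\dots,e_9$. The next lemma is classical, see \cite[Ch.~VI]{DO88}.

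\begin{lma}\label{lm:cremona}
For every $w\in W$, the class $wH$ contains a nonempty linear system without fixed components.
\end{lma}
\begin{proof}
By independence, no four of the points are coplanar. Therefore, the standard Cremona transformation centred at $p_1,\dots,p_4$ induces a birational map $Y\dashrightarrow Y'$ to another blow-up of $\PP^3$ at nine distinct points. It is an isomorphism outside the strict transforms of the six lines $\overline{p_ip_j}$ with $i<j\leq4$, and outside the corresponding six curves in $Y'$. In the standard bases, the pullback $\Pic(Y')\to\Pic(Y)$ is $s_a$.

Since $\Gamma\subset\PP^3$ is an intersection of quadrics, it has no trisecants. Hence, $\Gamma\subset Y$ misses the six curves and is mapped isomorphically to a curve $\Gamma'\subset Y'$. This curve satisfies $H'\cdot\Gamma'=4$ and $e_i'\cdot\Gamma'=1$ for all $i$. Its image in $\PP^3$ is therefore a smooth quartic of genus one through the nine new points. These points are independent, because $\Pic(Y')\to\Pic(\Gamma')$ is still injective.

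Thus, we can iterate this step and relabel the points at will. Every $w\in W$ is then the pullback by an isomorphism in codimension one from $Y$ to a blow-up of $\PP^3$. The strict transform of the system of hyperplanes has class $wH$ and no fixed component.
\end{proof}

\subsection{The class}
Set $b:=H-e_5-e_6-e_7-e_8$ and
\[
r_1:=e_8-e_9,\qquad r_2:=s_bs_a(b)=2a+3b .
\]
The reflections $s_b$, $s_{r_1}$ and $s_{r_2}$ belong to $W$, and $\langle r_1,r_2\rangle=3$. For $t\in\RR$, we define
\begin{equation}\label{eq:Dt}
D_t:=r_2+tr_1=5H-2(e_1+e_2+e_3+e_4)-3(e_5+e_6+e_7)-(3-t)e_8-te_9 .
\end{equation}
Let $\tau:=\frac{3+\sqrt5}2$, so that $\tau$ and $\tau^{-1}$ are the roots of $t^2-3t+1$. Set
\[
D:=D_\tau,\qquad D':=D_{1/\tau},\qquad w:=s_{r_1}s_{r_2}\in W.
\]
From $\langle D_s,D_t\rangle=-2+3(s+t)-2st$, we get
\begin{equation}\label{eq:pairing}
\langle D,D_t\rangle=\sqrt5\,(\tau-t),\qquad\langle D,D\rangle=\langle D',D'\rangle=0,\qquad\langle D,D'\rangle=5 .
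\end{equation}
We have $s_{r_1}D_t=D_{3-t}$ for all $t$, and $s_{r_2}D_t=t^2D_{1/t}$ for $t=\tau^{\pm1}$. Hence, $wD=\tau^2D$ and $wD'=\tau^{-2}D'$. Moreover, $w$ is the identity on the orthogonal complement of $D$ and $D'$. Since $\langle H,D\rangle=\langle H,D'\rangle=10$, it follows that
\begin{equation}\label{eq:orbit}
w^nH=H+2(\tau^{2n}-1)D+2(\tau^{-2n}-1)D'\qquad\text{for all }n\in\ZZ .
\end{equation}
In particular,
\begin{equation}\label{eq:Dlimit}
D=\lim_{n\to\infty}\tfrac12\tau^{-2n}w^nH ,
\end{equation}
and $D$ is pseudoeffective by Lemma~\ref{lm:cremona}.

\subsection{The pencil of quadrics}
The quadrics containing $\Gamma$ form a pencil. Each $g\in\Pic^2(\Gamma)$ with $2g\neq h$ determines a smooth member, namely the union of the lines spanned by the divisors in $|g|$. Its two rulings cut out $g$ and $h-g$ on $\Gamma$, and every smooth member arises from exactly one such pair.

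Let $S_g\subset Y$ be the strict transform of this quadric. It is the blow-up of $\PP^1\times\PP^1$ at nine points. Two different surfaces $S_g$ meet only along $\Gamma$. Let $f$ be the class of the ruling which cuts out $g$. Restriction embeds $\Pic(Y)$ into $\Pic(S_g)$ and turns $\langle\cdot,\cdot\rangle$ into the intersection form. We have
\[
\Pic(S_g)=\Pic(Y)\oplus\ZZ f,\qquad f^2=f\cdot e_i=0,\qquad f\cdot H=1 .
\]
As a lattice, this does not depend on $g$. On $S_g$, the curve $\Gamma$ has class $-K_{S_g}=2H-\sum e_i$, and
\[
\Gamma^2=-1,\qquad\Gamma\cdot r_1=\Gamma\cdot r_2=0 .
\]
The formula for reflections therefore extends $w$ to an isometry of $\Pic(S_g)$ which fixes $\Gamma$.

\begin{lma}\label{lm:general}
For all but countably many $g$, the class $D|_{S_g}$ is nef, and $D_t|_{S_g}$ is not pseudoeffective for any $t>\tau$.
\end{lma}
\begin{proof}
For all but countably many $g$, the restriction $\Pic(S_g)\to\Pic(\Gamma)$ is injective. Fix such a $g$, and let $C\neq\Gamma$ be an irreducible curve on $S_g$. By injectivity, $C$ is not disjoint from $\Gamma$, so $k:=C\cdot\Gamma\geq1$. Adjunction gives $C^2\geq k-2$, and thus
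\[
(C+k\Gamma)^2=C^2+k^2\geq0 .
\]
Hence, the effective class $C+k\Gamma$ lies in the closed positive cone of $S_g$. So does $D$, because $D^2=0$ and $D\cdot H>0$. Since $D\cdot\Gamma=0$, the Hodge index theorem yields
\[
D\cdot C=D\cdot(C+k\Gamma)\geq0 .
\]
This shows that $D|_{S_g}$ is nef. By \eqref{eq:pairing}, it has negative intersection with $D_t|_{S_g}$ for $t>\tau$.
\end{proof}

\begin{lma}\label{lm:special}
Infinitely many of the surfaces $S_g$ contain an irreducible curve $C\neq\Gamma$ with $D\cdot C<0$.
\end{lma}
\begin{proof}
Let $c:=f-e_5-e_9$. Then $c^2=-2$, $c\cdot\Gamma=0$, $c\cdot H=1$ and $c\cdot D_t=2-t$. For $n\geq0$, set $c_n:=w^nc$. Then $c_n^2=-2$ and $c_n\cdot\Gamma=0$. Using \eqref{eq:orbit} and $\tau^{-1}<2<\tau$, we get
\begin{align*}
c_n\cdot D&=c\cdot w^{-n}D=\tau^{-2n}(2-\tau)<0,\\
c_n\cdot H&=c\cdot w^{-n}H=1+2(\tau^{-2n}-1)(2-\tau)+2(\tau^{2n}-1)(2-\tau^{-1})\geq1 .
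\end{align*}
By the first line, the classes $c_n$ are pairwise distinct.

Write $c_n=f+x_n$ with $x_n\in\Pic(Y)$, and set $g_n:=-x_n|_\Gamma$. This class has degree $2$, since $c_n\cdot\Gamma=0$. As $\Pic(Y)\to\Pic(\Gamma)$ is injective, the $g_n$ are pairwise distinct. Also $2g_n\neq h$, because $H+2x_n\neq0$ in $\Pic(Y)$. Thus, we obtain infinitely many different surfaces $S_{g_n}$.

On $S:=S_{g_n}$, the line bundle $c_n$ is trivial along $\Gamma$ by construction. We claim that it has a nonzero section. Suppose not. Then $h^0(c_n-\Gamma)=0$, which means $h^2(-c_n)=0$ by Serre duality. Also $h^0(-c_n)=0$, since $H$ is nef and $c_n\cdot H>0$. Riemann-Roch gives $\chi(-c_n)=0$. Hence, $h^1(c_n-\Gamma)=h^1(-c_n)=0$. But then
\[
H^0(S,c_n)\to H^0(\Gamma,\cO_\Gamma)=\CC
\]
is surjective, a contradiction.

So $c_n$ is effective on $S$, and one of its components $C$ satisfies $D\cdot C<0$. Since $D\cdot\Gamma=0$, we have $C\neq\Gamma$.
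\end{proof}

\begin{prop}\label{pr:threefold}
The class $D=D_\tau$ on $Y$ is pseudoeffective, and $D_t$ is not pseudoeffective for $t>\tau$. The set $\Lnnf(D)$ is a Zariski dense countable union of subvarieties of codimension at least $2$.
\end{prop}
\begin{proof}
We have already seen that $D$ is pseudoeffective. A pseudoeffective class on $Y$ restricts to a pseudoeffective class on almost every member of the pencil. Hence, the claim on $D_t$ follows from Lemma~\ref{lm:general}.

Let $Z\subset Y$ be an irreducible surface. By Lemma~\ref{lm:cremona}, a very general point $y\in Z$ is not a base point of any $|w^nH|$. By \eqref{eq:Dlimit} and lower semicontinuity, $\nu(D,y)=0$. Therefore, $\Lnnf(D)$ contains no surface.

For the same reason, the pullback of each $w^nH$ to a resolution $\widetilde Z$ of $Z$ is effective. So the pullback of $D$ is pseudoeffective. By the Zariski decomposition on $\widetilde Z$, it has negative degree on only finitely many irreducible curves. Thus, $Z$ contains only finitely many $D$-negative irreducible curves.

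On the other hand, Lemma~\ref{lm:special} provides infinitely many such curves on $Y$, since different surfaces $S_g$ meet only along $\Gamma$. Their union is therefore Zariski dense. By Theorem~\ref{thm:facts}~(c), it is contained in $\Lnnf(D)$.
\end{proof}

\section{Proofs of the main results}\label{sc:proofs}

\begin{thmA}
\FirstStatement
\end{thmA}

\begin{proof}
Let $Y$ and $D_t$ be as in Section~\ref{sc:threefold}, and set $A:=\Gamma^2$. For $2\leq t\leq3$, consider
\[
M_t:=\begin{pmatrix}t-1&1\\1&t-2\end{pmatrix}\qquad\text{and}\qquad\alpha_t:=D_t\boxplus\theta_{M_t}\in N^1(Y\times A)_\RR .
\]
The class $\alpha_t$ is an affine function of $t$. By \eqref{eq:Dt} and Lemma~\ref{lm:abelian}, $\alpha_2$ and $\alpha_3$ are the classes of line bundles $L_2$ and $L_3$. We define
\[
X:=\PP(L_2\oplus L_3),\qquad L:=\cO_X(1),
\]
and let $\pi\colon X\to Y$ be the projection. Then $\dim X=6$.

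Since $\det M_t=t^2-3t+1$, the class $\theta_{M_t}$ is pseudoeffective exactly for $t\geq\tau$, and then it is nef. By Proposition~\ref{pr:threefold} and Lemma~\ref{lm:product}, $\alpha_t$ is therefore pseudoeffective if and only if $t=\tau$. Note that $\alpha_\tau=(3-\tau)L_2+(\tau-2)L_3$, with positive coefficients.

Let $\Delta_i\in|L-p^*L_i|$, $i=2,3$, be the divisors of Section~\ref{sc:split}. Proposition~\ref{pr:split} and Lemma~\ref{lm:product} show that $L$ is pseudoeffective and that
\[
\nu(L,x)=\nu(D,\pi(x))+(3-\tau)\mult_x\Delta_2+(\tau-2)\mult_x\Delta_3
\]
for all $x\in X$. Hence,
\[
\Lnnf(L)=\Delta_2\cup\Delta_3\cup\pi^{-1}\big(\Lnnf(D)\big).
\]
As $\pi$ is a surjective submersion, the theorem follows from Proposition~\ref{pr:threefold}.
\end{proof}

For the second main result, we need a linear matrix inequality with rational coefficients whose only solution is a prescribed algebraic point. It is well known in real algebraic geometry that such inequalities may have real but no rational solutions, see for example \cite{Sch16}. The following lemma is a variant of Hermite's method of detecting real roots by quadratic forms.

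Let $K\subset\RR$ be a number field with $\QQ$-basis $u_1,\dots,u_k$, and let $\iota\colon K\to\RR$ be the inclusion. Choose $\gamma\in K$ which is positive under $\iota$ and negative under all other real embeddings. This is possible since $K$ is dense in $K\otimes_\QQ\RR$. Let $V$ be the real affine space of $\QQ$-linear maps $\ell\colon K\to\RR$ with $\ell(1)=1$. It has dimension $k-1$. We call $\ell$ \emph{rational} if it takes values in $\QQ$; the rational points are dense in $V$. For $\ell\in V$, let $M(\ell)$ be the symmetric $2k\times2k$ matrix with the two diagonal blocks
\[
\big(\ell(u_iu_j)\big)_{i,j}\qquad\text{and}\qquad\big(\ell(\gamma u_iu_j)\big)_{i,j}.
\]

\begin{lma}\label{lm:matrix}
The matrix $M(\ell)$ is positive semidefinite if and only if $\ell=\iota$.
\end{lma}
\begin{proof}
Extend $\ell$ to an $\RR$-linear form on $K\otimes_\QQ\RR$, which is a product of copies of $\RR$ and $\CC$. The matrix $M(\ell)$ is positive semidefinite if and only if $\ell(x^2)\geq0$ and $\ell(\gamma x^2)\geq0$ for all $x$ in this algebra. This holds for $\ell=\iota$.

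Conversely, assume that it holds. Every element of a complex factor is a square, so $\ell$ vanishes on the complex factors. Thus, $\ell=\sum c_\sigma\sigma$, where $\sigma$ runs over the real embeddings. The two conditions give $c_\sigma\geq0$ and $c_\sigma\sigma(\gamma)\geq0$. Hence, $c_\sigma=0$ for $\sigma\neq\iota$, and $\ell(1)=1$ gives $\ell=\iota$.
\end{proof}

\begin{thmB}
\SecondStatement
\end{thmB}

\begin{proof}
Write $D=\sum_jd_jZ_j$ with divisor classes $Z_j$ and coefficients $d_j$ in a number field $K\subset\RR$. Enlarging $K$ if necessary, we may assume that its degree $k$ is at least $2$. Let $\Gamma=\CC/\Lambda$ be an elliptic curve and $A:=\Gamma^{2k}$. For $\ell\in V$, set
\[
\alpha(\ell):=\Big(\sum_j\ell(d_j)Z_j\Big)\boxplus\theta_{M(\ell)}\in N^1(Y\times A)_\RR .
\]
This is an affine function of $\ell$ which takes rational points to rational classes. By Lemmas~\ref{lm:product}, \ref{lm:abelian} and \ref{lm:matrix}, $\alpha(\ell)$ is pseudoeffective if and only if $\ell=\iota$. Moreover, $\alpha(\iota)=D\boxplus\theta_{M(\iota)}$.

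Choose affinely independent rational points $\ell_1,\dots,\ell_k\in V$ such that $\iota=\sum\tau_i\ell_i$ with $\tau_i>0$ and $\sum\tau_i=1$. Choose $N>0$ such that each $N\alpha(\ell_i)$ is the class of a line bundle $L_i$. We define
\[
X:=\PP(L_1\oplus\dots\oplus L_k),\qquad L:=\cO_X(1),\qquad R:=N\theta_{M(\iota)}+\sum_i\tau_i[\Delta_i],
\]
where the form $\theta_{M(\iota)}$ is pulled back from $A$. Let $\pi\colon X\to Y$ be the projection. By \eqref{eq:decomposition}, $c_1(L)=N\pi^*D+\{R\}$.

\smallskip
(i) The set $\Sigma$ of Proposition~\ref{pr:split} consists of the single point $(\tau_1,\dots,\tau_k)$. The formula follows from \eqref{eq:split} and Lemma~\ref{lm:product}, since $\theta_{M(\iota)}$ is nef.

\smallskip
(ii) The map is clearly well defined and injective. Let $T'$ be a closed positive current in $c_1(L)$. By (i), its Lelong numbers along $\Delta_i$ are at least $\tau_i$. Siu's decomposition theorem \cite{Siu74} shows that $T'-\sum\tau_i[\Delta_i]$ is positive. Fix a smooth closed form $\vartheta\in D$. Then
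\[
T'-\sum_i\tau_i[\Delta_i]=N\big(\pi^*\vartheta+\theta_{M(\iota)}+dd^cq\big)
\]
for a quasiplurisubharmonic function $q$ on $X$. We show that $q$ is constant on the fibres of $\pi$, where the constant $-\infty$ is allowed.

On each fibre of $X\to Y\times A$, the function $q$ is plurisubharmonic or identically $-\infty$, hence constant. So $q$ descends to an upper semicontinuous function on $Y\times A$.

Both blocks of $M(\iota)$ are positive multiples of $uu^{\mathsf T}$, where $u=(u_1,\dots,u_k)\in\RR^k$. Let $P\subset\RR^k$ be the hyperplane orthogonal to $u$. Since $k\geq2$, the group $\sum\ZZ u_i$ is dense in $\RR$. Therefore, $P+\ZZ^k$ is dense in $\RR^k$. It follows that the complex vector space $F:=(P\otimes\CC)^{\oplus2}$ has dense image in $A$.

The form $\theta_{M(\iota)}$ vanishes along $F$. For $y\in Y$ and $z\in A$, the function $v\mapsto q(y,z+v)$ on $F$ is therefore plurisubharmonic or identically $-\infty$. It is bounded above, so it is constant. By density and upper semicontinuity, $q(y,z')\geq q(y,z)$ for all $z'\in A$. By symmetry, $q(y,\cdot)$ is constant.

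Thus, $q=q_0\circ\pi$. Restricting to local sections of $\pi$ which are constant in the factor $A$, we see that $q_0$ is $\vartheta$-plurisubharmonic. The current $T:=\vartheta+dd^cq_0\in D$ is closed and positive, and $T'=N\pi^*T+R$.
\end{proof}

\section{Weak positivity and families}\label{sc:applications}
\noindent
Throughout this section, $X$ and $L$ are as in the proof of Theorem~\ref{thm:dense}.

\begin{proof}[Proof of Corollary~\ref{cr:consequences}]
(i) By Theorem~\ref{thm:facts}~(a), the curvature current of such a metric has a positive Lelong number at each point of $\Lnnf(L)$.

(ii) Let $G$ be ample. Weak positivity of $L$ over a Zariski open set $U$ means that for every $j\geq1$, some positive multiple of $jL+G$ is generated over $U$ by its global sections. In that case, $\nu(jL+G,x)=0$ for all $j$ and all $x\in U$. By \eqref{eq:limit}, $U$ is disjoint from $\Lnnf(L)$, so it is empty.

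(iii) Suppose that $f^*L=P+Z$ numerically, with $P$ nef and $Z$ effective. Let $U\subset X$ be the nonempty Zariski open set, outside the image of the support of $Z$, over which $f$ is an isomorphism. Let $G'$ be an ample class on $X'$. For $\eps>0$, choose a Kähler form $\omega_\eps\in P+\eps G'$. The current $f_*(\omega_\eps+[Z])$ is closed, positive and smooth on $U$. Its class tends to $c_1(L)$ as $\eps\to0$. By lower semicontinuity, $\nu(L,\cdot)$ vanishes on $U$. This contradicts Theorem~\ref{thm:dense}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cr:variants}]
In each case, we apply Proposition~\ref{pr:split} and use its notation.

(i) Take $B=X$, $L_1=L$ and $L_2$ ample. Then $\xi$ is big. If $x\notin\Delta_2$, the choice $t=(0,1)$ in \eqref{eq:split} gives $\nu(\xi,x)=0$. If $x\in\Delta_2$, then $x\notin\Delta_1$, and the minimum in \eqref{eq:split} vanishes if and only if $\nu(L,p(x))=0$. So $\Lnnf(\xi)$ is a copy of $\Lnnf(L)$ in the section $\Delta_2\cong X$.

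(ii) Let $C$ be a smooth projective curve of genus $2$. Take $B=X\times C$, $L_1=\pr_X^*L$ and $L_2=-K_B-L_1$. Then
\[
-K_{\PP(E)}=2\xi-p^*(K_B+L_1+L_2)=2\xi .
\]
The class $L(t)$ has degree $-2t_2$ on the curves $\{x\}\times C$, so $\Sigma=\{(1,0)\}$. Hence, $\xi$ is pseudoeffective, and its non-nef locus contains $p^{-1}(\Lnnf(L)\times C)$.

(iii) We may assume that $s\geq2$. Take $B=X^s$ and $L_i=\pr_i^*L$ for $i=1,\dots,s$. Every $L(t)$ is pseudoeffective. By Lemma~\ref{lm:product}, the expression in \eqref{eq:split} is linear in $t$, so its minimum is attained at a vertex. This gives
\[
\Lnnf(\xi)=\bigcap_{i=1}^s\Big(\Delta_i\cup(\pr_i\circ p)^{-1}\big(\Lnnf(L)\big)\Big).
\]
This set is a countable union of subvarieties. Each of them lies in a set defined by the vanishing of $m$ fibre coordinates and by $s-m$ proper conditions on different factors of $B$, for some $m$. So each has codimension at least $s$. The union contains $p^{-1}(\Lnnf(L)^s)$, which is Zariski dense.
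\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Let $U\subset\PP^1$ parametrize the smooth quadrics containing $\Gamma$. Their strict transforms in $Y$ form a smooth projective family $\mathcal S\to U$. Set $\mathcal X:=X\times_Y\mathcal S$, and let $\mathcal L$ be the pullback of $L$. The fibre of $\mathcal X\to U$ corresponding to a surface $S=S_g$ is the projectivization of $L_2\oplus L_3$ over $S\times A$, and it has dimension $5$.

By Proposition~\ref{pr:split} and Lemma~\ref{lm:product}, $\mathcal L$ is big on this fibre if and only if both $D_t|_S$ and $\theta_{M_t}$ are big for some $t\in[2,3]$. By Lemma~\ref{lm:abelian}, this means that $D_t|_S$ is big for some $t\in(\tau,3]$. By Lemma~\ref{lm:general}, at most countably many surfaces $S$ have this property.

Now let $S$ be one of the infinitely many surfaces of Lemma~\ref{lm:special}, and let $C\subset S$ be a curve with $D\cdot C<0$. For small $\eps>0$, we have on $S$
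\[
(D-\eps C)^2=-2\eps\,D\cdot C+\eps^2C^2>0\qquad\text{and}\qquad(D-\eps C)\cdot H>0 .
\]
Hence, $D|_S-\eps C$ is big, and so is $D|_S$. Since bigness is an open condition on classes, $D_t|_S$ is big for $t$ slightly larger than $\tau$. Thus, $\mathcal L$ is big on infinitely many fibres.
\end{proof}

\end{document}
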